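# Nearly Tight FPT Approximations for $k$-Means When Clients Can Be Centers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $k$-Median and $k$-Means in general metrics when every client is a permitted center. For $k$-Means we lower the approximation ratio achievable in fixed-parameter time from $1+8/e+\varepsilon\approx3.94$ to $2.6$, and we raise the hardness from $1+3/e\approx2.10$ to $227/92\approx2.467$. If the optimum is charged the radius of each cluster for each of its clients, we determine the best fixed-parameter ratios exactly. They are $227/92$ for $k$-Means and $29/20$ for $k$-Median.

## 1 Introduction

How much easier is clustering when a center may be placed at any client? Cohen-Addad, Gupta, Kumar, Lee and Li [CGK+19] approximate $k$-Median within $1+2/e+\varepsilon$ and $k$-Means within $1+8/e+\varepsilon$ in FPT time $f(k,\varepsilon)n^{O(1)}$. They also show that these ratios are optimal under Gap-ETH. Their hard instances, however, forbid opening a client.

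In the *non-bipartite* case, where every client is a candidate center, the same reduction gives only $1+1/e$ for $k$-Median and $1+3/e$ for $k$-Means. Closing the gap for $k$-Median is posed as a question in [CGK+19], and Anand and Lee [AL24] narrowed it with an FPT $1.546$-approximation. For $k$-Means we know of no published improvement on $1+8/e$.

**Our Results.** Our main algorithm is for $k$-Means.

**Theorem 1 (Algorithm for $k$-Means).** *Non-bipartite $k$-Means has a randomized $2.6$-approximation algorithm that runs in time $f(k)n^{O(1)}$.*

This is within $5.4\%$ of the best possible ratio. Write $z=1$ for $k$-Median and $z=2$ for $k$-Means, and let
$$\alpha_1=\tfrac{29}{20},\qquad \alpha_2=\tfrac{227}{92}.$$

**Theorem 2 (Hardness).** *For every $\varepsilon>0$, approximating the non-bipartite problem within $\alpha_z-\varepsilon$ is NP-hard, and under Gap-ETH it is impossible in time $f(k)n^{O(1)}$. This holds even if every point is both a client and a candidate center.*

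**Clusters charged by radius.** Let $\mathsf{RAD}$ be the minimum of $\sum_i|C_i|R_i^z$ over partitions of the clients into clusters $C_1,\dots,C_k$ with centers $c_1,\dots,c_k$, where $R_i=\max_{j\in C_i}d(j,c_i)$. If the clients of each optimal cluster are equidistant from its center, then $\mathsf{RAD}=\mathsf{OPT}$, however the radii of different clusters compare. Against this benchmark the bounds meet.

**Theorem 3 (Tight bound by radii).** *For $z\in\{1,2\}$ and each fixed $\varepsilon>0$, a randomized algorithm running in time $f(k)n^{O_\varepsilon(1)}$ finds, on every non-bipartite instance, $k$ centers of cost at most $(\alpha_z+\varepsilon)\mathsf{RAD}$. Under Gap-ETH, $\alpha_z$ cannot be replaced by a smaller constant.*

We believe that $\alpha_z+\varepsilon$ is achievable against $\mathsf{OPT}$ on all instances, but we do not prove this. For $k$-Means the threshold lies in $[227/92,\,2.6]$.

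**Roadmap.** Section 2 proves Theorem 1, with one analytic lemma deferred to Appendix A. Section 3 gives the hardness results. Appendix B gives the algorithmic part of Theorem 3.

### 1.1 Our Techniques

As in [CGK+19], we pass to a core-set and guess a leader and a radius for each optimal cluster. As in [AL24], we round a linear program and sometimes open a client in place of a cluster's center.

The new gain is that one opened client can serve two or three clusters at once. Three steps make this usable.

- A branching procedure learns which clients are close to which clusters. It is a metric version of the container argument of Kleitman and Winston [KW82].
- A market equilibrium decides which clusters share a client and which of them gives up its center.
- Sharing correlates the clusters. We confine the correlations to blocks of constant size and sample the centers of each block jointly, in the style of Sherali–Adams.

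The lower bound uses Feige's coverage gadget [Fei98] with two provers. As in [AL24], it limits the value of an opened client by counting what that client touches.

### 1.2 Related Work

The bounds $1+2/e$ and $1+8/e$ go back to the reduction of Guha and Khuller [GK99]. Manurangsi [Man20] strengthened the running-time lower bound of [CGK+19] to exclude time $f(k)n^{o(k)}$. With arbitrary candidate centers, a recent preprint [Ope26] achieves $1+2/e+\varepsilon$ for $k$-Median in polynomial time. For metric $k$-Means, the polynomial-time ratio $4.9+\varepsilon$ is given in [ACC+26].

In the non-bipartite case, choosing the centers from a sample of clients gives $4+\varepsilon$ for $k$-Means in FPT time [GJK20, PSS26]. Anand and Lee [AL24] proved $1.416$-hardness for $k$-Median in polynomial time under the Unique Games Conjecture.

### 1.3 Preliminaries

An instance consists of a metric $(V,d)$ with $n=|V|$, clients $C$ and candidate centers $\mathbb F$ with $C\subseteq\mathbb F\subseteq V$, and an integer $k$. We seek $F\subseteq\mathbb F$ with $|F|\le k$ minimizing $\sum_{j\in C}d(j,F)^z$.

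A *length* is the $z$-th power of a distance, and $x_+=\max(x,0)$. By convexity,
$$(\ell^{1/z}+m^{1/z})^z\le2^{z-1}(\ell+m),\qquad(\ell^{1/z}+2\rho^{1/z})^z\le3^{z-1}(\ell+2\rho).\tag{1}$$

## 2 The Approximation Algorithm

Fix $\varepsilon\in(0,1/20]$. Sections 2.2–2.4 apply to both values of $z$ and are used again in Appendix B.

### 2.1 The Intuition

Suppose the LP assigns each client half to each of two clusters, always at distance 1. If we sample one center per cluster, a client is missed with probability $1/4$ and then travels distance 3.

Now open a client that lies between two clusters, and drop the center of one of them. All clients of both clusters are then within distance 2 of an open point. Suppose each cluster is dropped with probability $p$ and covered in this way with probability $2p$, roughly independently. A client then pays
$$1+3\Big(\frac{1+p}2\Big)^2+5\Big(\frac{1-2p}2\Big)^2$$
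in expectation. The minimum is $227/92$, attained at $p=7/23$.

In general, some clusters have few potential partners, and the available clients lie at different distances. Prices resolve both issues: a cluster that is harder to cover accepts a larger share of the drops.

### 2.2 Client Reduction and Distance Estimates

**Theorem 4 (Core-sets [Che09]).** *In randomized polynomial time one can compute $C'\subseteq C$ of size $(k\log n/\varepsilon)^{O(1)}$ and weights $w_j$ with the following property. With probability at least $1-\varepsilon/4$, the weighted cost of every set of at most $k$ centers is within a factor $1\pm\varepsilon$ of its true cost.*

This construction samples uniformly from each part of a partition of $C$. Hence the weights sum to $|C|$, and each client has expected weight 1, where $w_j=0$ outside $C'$. From now on, clients are members of $C'$.

Fix a *reference clustering* with centers $c_i$, in which client $j$ belongs to cluster $i(j)$. For Theorem 1 it is an optimal clustering. Discard clusters that miss $C'$, and keep writing $k$ for the number of clusters. We refer to clusters by their *indices* $i\in[k]$.

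Guess the largest connection distance $D$ of the reference clustering, among $n^2$ possibilities. The case $D=0$ is trivial. Let $\Lambda$ consist of $\infty$ and the numbers $(\varepsilon D^z/n)(1+\varepsilon)^t$ for $t=0,1,\dots$, up to the first one that is at least $D^z$. Let $\langle x\rangle$ denote $x$ rounded up to $\Lambda$.

Each index has a *leader* $l_i\in C'$ and a *radius* $\rho_i\in\Lambda$ with $d(l_i,c_i)^z\le\rho_i$. For Theorem 1, $l_i$ is the client nearest to $c_i$ and $\rho_i=\langle d(l_i,c_i)^z\rangle$. Put
$$\lambda_i(j)=\max\{\rho_i,\langle d(j,c_i)^z\rangle\},\qquad W=\sum_jw_j\lambda_{i(j)}(j),\qquad b_j=\min_i\big(d(j,l_i)+3\rho_i^{1/z}\big)^z.$$
The triangle inequality gives $\sum_jw_jb_j\le5^zW$. In the setting of Theorem 1, $W\le(1+O(\varepsilon))\mathsf{OPT}$.

We cannot guess the functions $\lambda_i$. Instead we find lower bounds on them that nearly satisfy the triangle inequality. For $L:C'\to\Lambda$ and a client $u$ with $L(u)<\infty$, define
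$$L^u(j)=\big\langle(d(j,u)-L(u)^{1/z})_+^z\big\rangle,\qquad \mathrm{def}(L,u)=\sum_jw_j\big(\min\{b_j,L^u(j)\}-L(j)\big)_+.$$

**Lemma 5 (Estimates).** *In time $(k\log n/\varepsilon)^{O(k^2/\varepsilon)}n^{O(1)}$ we can list tuples $(l_i,\rho_i,L_i)_{i\in[k]}$ such that one of them has the correct leaders and radii and satisfies, for every $i$:*

1. *$\rho_i\le L_i(j)\le\lambda_i(j)$ and $d(j,l_i)\le L_i(j)^{1/z}+\rho_i^{1/z}$ for all $j$;*
2. *$\mathrm{def}(L_i,u)\le(\varepsilon/k)\sum_jw_jb_j$ whenever $L_i(u)<\infty$.*

*Proof.* Enumerate the leaders and radii. For each $i$, start from
$$L(j)=\max\{\rho_i,\langle(d(j,l_i)-\rho_i^{1/z})_+^z\rangle\},$$
which satisfies item 1. While some $u$ violates item 2, take the first such $u$ and branch on two possibilities.

- If $L(u)<\lambda_i(u)$, move $L(u)$ to the next element of $\Lambda$.
- If $L(u)=\lambda_i(u)$, replace $L$ by $\max\{L,L^u\}$.

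The correct branch preserves item 1, in the second case by the triangle inequality.

On any path, the first step occurs at most $|C'||\Lambda|$ times. The second step raises $\sum_jw_j\min\{b_j,L(j)\}$ by $\mathrm{def}(L,u)$, so it occurs at most $k/\varepsilon$ times. A path is determined by the positions of its steps of the second kind, which gives the bound. ∎

This running time is FPT, since $(\log n)^t\le t^{O(t)}n$. We analyze the tuple given by the lemma. Note that $L_i(l_i)=\rho_i$.

### 2.3 Reduction to Choosing a Plan

Let $F_i=\{f\in\mathbb F:d(f,l_i)^z\le\rho_i\}$, so that $c_i\in F_i$. Let $K$ be a constant depending on $\varepsilon$.

Our LP has nonnegative variables $\mu_{ji}$ and $\xi_{ji}$. For each $B\subseteq[k]$ with $|B|\le K$, it also has a probability distribution $P_B$ on tuples $f\in\prod_{i\in B}F_i$, and nonnegative variables $\omega_{jB}(f,i)$ for $i\in B$. It minimizes $\sum_{j,i}w_j\xi_{ji}$ subject to
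$$\sum_i\mu_{ji}=1,\qquad \xi_{ji}\ge L_i(j)\mu_{ji},\qquad\sum_{i\in B}\omega_{jB}(f,i)\le P_B(f),$$
$$\sum_f\omega_{jB}(f,i)=\mu_{ji},\qquad\sum_f\omega_{jB}(f,i)\,d(j,f_i)^z\le\xi_{ji}.$$
Here $L_i(j)=\infty$ forces $\mu_{ji}=0$. The reference clustering gives a feasible solution of value $W$.

**Algorithm 1.**

1. Compute a core-set. For each $D$ and each tuple of Lemma 5, solve the LP and carry out step 2.
2. Try every partition of $[k]$ into blocks of size at most $K$, every $I\subseteq[k]$, and every $O\subseteq C'$ with $|O|\le|I|$. For each block $B$, independently draw $f\sim P_B$. Open $O$ and the centers $f_i$ with $i\notin I$.
3. Return the cheapest solution found.

We derandomize the draws in step 2 by conditional expectations. The algorithm runs in time $f(k,\varepsilon)n^{K+O(1)}$. Since step 2 is exhaustive, it suffices to show that some distribution over its choices is good.

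**Definition 6 (Plan).** A *cover* is a pair $(u,S)$ with $u\in C'$, $S\subseteq[k]$, and $L_i(u)\le(z+1)\rho_i$ for all $i\in S$. Using it means opening $u$ and *dropping* one index of $S$. Each $i\in S$ is then *covered* at length $m_i=L_i(u)$.

A *plan* draws a partition of $[k]$ into blocks of size at most $K$. Then, independently for each block, it draws covers on disjoint subsets of that block, together with their dropped indices.

Fix a client $j$ and consider only indices with $\mu_{ji}>0$. Write
$$\mu_i=\mu_{ji},\qquad\ell_i=\xi_{ji}/\mu_{ji},\qquad\ell_{\min}=\min_i\ell_i,\qquad\beta=\min_i3^{z-1}(\ell_i+2\rho_i).$$
Then $\ell_i\ge L_i(j)\ge\rho_i$, $\beta\le3^z\ell_{\min}$, and $j$ contributes $w_j\sum_i\mu_i\ell_i$ to the LP.

Each block $B$ of mass $\nu_B=\sum_{i\in B}\mu_i>0$ makes a random *offer* to $j$. It picks a representative $i\in B$ with probability $\mu_i/\nu_B$, and independently declares a *hit* with probability $\nu_B$. The offer is
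$$X_B=\begin{cases}\ell_i&\text{if there is a hit and }i\text{ is not dropped},\\2^{z-1}(\ell_i+m_i)&\text{otherwise, if }i\text{ is covered},\\\infty&\text{otherwise.}\end{cases}$$
Let $X_j=\min\{\beta,\min_BX_B\}$.

**Lemma 7 (Offers).** *For every plan, Algorithm 1 finds a solution of weighted cost at most $\sum_jw_j\,\mathbb E[X_j]+O(\varepsilon)W$.*

*Proof.* Follow the plan, with centers drawn from the distributions $P_B$.

For each $i$, either a point of $F_i$ is open, or a client $u$ with $d(u,l_i)\le3\rho_i^{1/z}$ is open. So $j$ always pays at most $b_j$.

If $u$ covers $i$, then $d(j,u)\le L_i^u(j)^{1/z}+m_i^{1/z}$. By (1) and the previous bound, $j$ pays at most
$$2^{z-1}(\ell_i+m_i)+2^{z-1}\big(\min\{b_j,L_i^u(j)\}-L_i(j)\big)_+.$$
Each index is covered at most once. By Lemma 5, the second terms therefore have total weight $O(\varepsilon)W$, and we ignore them below.

Next, $j$ pays at most $\beta$. If the minimizing index is not dropped, this follows from Lemma 5 and (1). If it is dropped, it is covered, and $2^{z-1}(\ell_i+m_i)\le3^{z-1}(\ell_i+2\rho_i)$.

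Finally, couple the draw $f\sim P_B$ with the offer so that tuple $f$, representative $i$ and a hit occur together with probability $\omega_{jB}(f,i)$. The LP constraints allow this. They also give $\mathbb E[d(j,f_i)^z\mid i,\text{hit}]\le\ell_i$. The minimum is concave and monotone, so Jensen's inequality lets us replace $d(j,f_i)^z$ by $\ell_i$. ∎

### 2.4 A Market for Covers

A *market* consists of a set of indices and the following data.

- There is a finite set of *edges* $e=(u,S)$ with $|S|\in\{1,2\}$. It includes a *loop* $(l_i,\{i\})$ for each index $i$.
- Each $i\in S$ has a continuous *bid* $y_{ei}(s)\le s$, defined for *levels* $s\in[-1/2,1]$. On loops, $y_{ei}(s)=s$.
- There is a *demand* $Q(s)$, a step function with values in $\{1/M,2/M,\dots,1\}$. At a jump, $Q(s)$ is the closed interval between the two adjacent values.

Given levels $s_i$, an edge is *tight* if its bids sum to 1. In both of our applications, every tight edge is a cover.

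**Lemma 8 (Market).** *There are levels $s_i\in[0,1]$ at which the bids on every edge sum to at most 1.*

*Suppose that each component of the graph of tight non-loop edges is bipartite or has all demands at most $2/3$. Then for each integer $h\ge1$ there are $q_i\in Q(s_i)$ and a plan that uses tight edges and has blocks of size at most $2(2M)^h$, with these properties.*

1. *The partition makes each index* regular *with probability at least $1-2/h$.*
2. *Given the partition, a regular index $i$ is covered with probability $q_i$.*
3. *Given also that $e$ covers $i$, the index $i$ is dropped with probability $y_{ei}(s_i)\in[0,s_i]$.*

*Proof.* Give each non-loop edge a variable $x_e\in[0,2]$, and let $x(i)$ be the sum of these variables at $i$. By Kakutani's theorem there are $x$, $s$ and $q$ such that:

- $x_e$ maximizes $x_e\big(\sum_iy_{ei}(s_i)-1\big)$ over $[0,2]$;
- $s_i$ maximizes $s_i(q_i-x(i))$ over $[-1/2,1]$;
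- $q_i\in Q(s_i)$.

If $x(i)>q_i$, then $s_i=-1/2$. The bids on every edge at $i$ then sum to less than 1, so $x(i)=0$, a contradiction. Hence $x(i)\le q_i\le1$. It follows that no bids sum to more than 1, and that $x$ is supported on tight edges.

If $x(i)<q_i$, then $s_i=1$, and we put the missing amount on the loop at $i$. Every index now lies on a tight edge. The bids on a tight edge are nonnegative because each is at most 1, so $s_i\ge0$.

Replace $x$ by a vertex of the nonempty polytope
$$\{x\ge0\text{ on tight edges}:\ \lfloor Mq_i\rfloor\le Mx(i)\le\lceil Mq_i\rceil\text{ for all }i\},$$
and reset $q_i=x(i)$, which still lies in $Q(s_i)$. As with any vertex of a fractional $b$-matching polytope, $Mx$ is half-integral and its support columns are linearly independent [Sch03]. So the support has maximum degree at most $2M$, and each component is a tree plus at most one edge.

Root these trees and pick a uniform residue $r$ modulo $h$. Delete the tree edges from each depth congruent to $r$ to the next depth. The remaining components are the blocks, and each has at most $2(2M)^h$ indices. Call an index regular if it lost no edge. This has probability at least $1-2/h$.

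Within a block, view loops as pendant edges. Then $x$ lies in the matching polytope. In the bipartite case the degree constraints suffice. If all degrees are at most $2/3$, an odd set $U$ with $|U|\ge3$ spans weight at most $|U|/3\le(|U|-1)/2$, so Edmonds' theorem applies [Sch03].

In each block, independently draw a matching with marginals $x$. On each chosen edge $e$, drop exactly one index, namely $i$ with probability $y_{ei}(s_i)$. ∎

### 2.5 Approximation Ratio

Now let $z=2$, and set
$$G(y)=1+1.1y,\qquad g(y)=1.205+0.78y,\qquad\gamma=g(1/2)=1.595.$$

Our market has an edge $(u,\{i,i'\})$ whenever $L_i(u)$ and $L_{i'}(u)$ are finite. At level $s$, index $i$ bids the number $y$ satisfying
$$L_i(u)\,G(y)=\rho_i\,G(s).$$
The demand is $0.45$ below level $3/4$ and $0.28$ above it, so we may take $M=100$. A tight edge has $L_i(u)\le2.1\rho_i$ at both ends, so it is a cover. We use the plan of Lemma 8 with $h=\lceil1/\varepsilon\rceil$.

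Consider an index at level $s$ with radius $\rho$. A *pure state* of this index is specified by $y\in[0,s]$ and a value $q$, where $q=0.45$ is allowed for $s\le3/4$ and $q=0.28$ for $s\ge3/4$. In this state the index is covered with probability $q$, at length $m=\rho G(s)/G(y)$. If covered, it is dropped with probability $y$. Given the partition, the law of a regular index is a mixture of pure states.

Suppose such an index has length $\ell\ge\rho$ for a client and represents a block of mass $\nu$. Its offer exceeds $x$ with probability
$$Z(x)=\begin{cases}1&x<\ell,\\1-\nu+\nu qy&\ell\le x<2\ell+2m,\\(1-\nu)(1-q)&x\ge2\ell+2m.\end{cases}$$
Define its *excess* as $E=\int_0^\beta Z(x)^{1/\nu}dx-\ell$.

**Lemma 9 (One index).** *Let $\ell\ge\ell_{\min}$ and $\beta\le\min\{3\ell+6\rho,\,9\ell_{\min}\}$. Define $t$ by $\ell\,G(t)=\rho\,G(s)$. For every pure state and every $\nu\in(0,1]$:*

1. *$E\le\ell\,g(t_+)$;*
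2. *if $t>1/2$, then $\nu(E-\gamma\ell)\le0.78\,(1-\nu)(t-\tfrac12)\,\ell_{\min}$.*

The proof is in Appendix A.

**Lemma 10.** *Every client satisfies $\mathbb E[X_j]\le(2.595+18/h)\sum_i\mu_i\ell_i$.*

*Proof.* Condition on the partition. The offers are independent and the masses $\nu_B$ sum to 1. By the weighted AM–GM inequality,
$$\Pr[\min_BX_B>x]=\prod_B\Pr[X_B>x]\le\sum_B\nu_B\Pr[X_B>x]^{1/\nu_B}.$$
Since $r\mapsto r^{1/\nu_B}$ is convex, we may move the average over representatives and pure states outside the power. Integrating over $[0,\beta]$ gives
$$\mathbb E[X_j\mid\text{partition}]\le\sum_i\mu_i(\ell_i+E_i)+\beta\sum_{i\text{ not regular}}\mu_i.$$
Here $E_i$ is the average excess of $i$, with $\nu$ equal to the mass of its block. For an index that is not regular we use any pure state at its level, since $\ell_i+E_i\ge0$. The last term has expectation at most $18\ell_{\min}/h$.

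It remains to show that $\sum_i\mu_iE_i\le\gamma\sum_i\mu_i\ell_i$. Let $t_i$ be the value of $t$ for index $i$. For $i\ne i'$, the market contains the edge $(j,\{i,i'\})$. Its bids are at least $t_i$ and $t_{i'}$, because $L_i(j)\le\ell_i$ and $L_{i'}(j)\le\ell_{i'}$. Hence $t_i+t_{i'}\le1$.

If every $t_i\le1/2$, part 1 of Lemma 9 finishes the proof. Otherwise some index $i_0$ has $t_{i_0}=1/2+\delta$ with $0<\delta\le1/2$, and all others have $t_i\le1/2-\delta$. Part 1 gives
$$\sum_{i\ne i_0}\mu_i(E_i-\gamma\ell_i)\le-0.78(1-\mu_{i_0})\,\delta\,\ell_{\min}.$$
The block of $i_0$ has mass at least $\mu_{i_0}$, so part 2 gives
$$\mu_{i_0}(E_{i_0}-\gamma\ell_{i_0})\le0.78(1-\mu_{i_0})\,\delta\,\ell_{\min}.$$
Adding the two inequalities proves the claim. ∎

### 2.6 Putting It All Together

Take $K=2\cdot200^h$. By Lemmas 7 and 10, Algorithm 1 finds a solution of weighted cost at most $(2.595+O(\varepsilon))W$. If the core-set succeeds, its true cost is at most $(2.595+O(\varepsilon))\mathsf{OPT}$.

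Choose $\varepsilon$ to be a sufficiently small absolute constant. Then the ratio is at most $2.6$ and $K=O(1)$. Repeating the algorithm gives success with high probability. This proves Theorem 1.

## 3 Hardness of Approximation

### 3.1 Label Cover

A Label Cover instance has a bipartite multigraph with sides $U$ and $U'$, label sets $\Sigma$ and $\Sigma'$, and a projection $\pi_e:\Sigma\to\Sigma'$ on each edge. An edge $e=(u,v)$ is satisfied if the label of $u$ projects to the label of $v$. The value is the largest fraction of edges that one labeling satisfies.

**Theorem 11 ([Raz98]; [CGK+19, Section 3.1]).** *For every $\eta>0$, consider instances in which all vertices of $U$ have equal degree and $|\Sigma'|$ is bounded by a suitable constant depending on $\eta$. Distinguishing value 1 from value below $\eta$ is NP-hard. Under Gap-ETH, it cannot be done in FPT time with parameter $|U|$.*

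### 3.2 From Label Cover to Clustering

**Construction.** Set $k=|U|$ and create a point $(u,a)$ for each $u\in U$ and $a\in\Sigma$.

A random *test* $(e,e',x)$ consists of a uniform edge $e=(u,v)$, an independent uniform edge $e'=(u',v)$ at $v$, and a uniform function $x:\Sigma'\to\{0,1\}$. The test *touches* $u$ and $u'$. It is *adjacent* to $(u,a)$ if $x(\pi_e(a))=0$, and to $(u',a')$ if $x(\pi_{e'}(a'))=1$.

A test of probability $r$ gives $\lfloor Nr\rfloor$ clients. We take $N$ to be $\lceil1/\varepsilon\rceil$ times the total number of tests and points $(u,a)$. Distances between distinct points are as follows.

- A client and a point $(u,a)$ are at distance 1 if they are adjacent, and 3 otherwise.
- Two clients are at distance 2 if they touch a common vertex, and 3 otherwise.
- Two points of the form $(u,a)$ are at distance 2.

Two points with a common neighbor at distance 1 are at distance 2, so this is a metric. Every point is a candidate center.

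**Completeness.** Given a satisfying labeling $\sigma$, open the points $(u,\sigma(u))$. Both ends of a test project to the same label, so every client is at distance 1 from a center. Hence $\mathsf{OPT}\le\mathsf{RAD}\le N$.

**Soundness.** Suppose the value is below $\eta=\varepsilon^3$, and fix $k$ centers. Let $A_u$ be the set of labels opened at $u$, and let $n_u=|A_u|$. Let $T$ be the set of vertices touched by opened clients. An opened client touches at most two vertices, so
$$\mathbb E_u\big[n_u+\tfrac12\mathbf 1_T(u)\big]\le1.\tag{2}$$

We first claim that $\pi_e(A_u)$ and $\pi_{e'}(A_{u'})$ intersect with probability at most $3\varepsilon$. By (2), the probability that $n_u$ or $n_{u'}$ exceeds $1/\varepsilon$ is at most $2\varepsilon$.

For the other case, label each $u$ by a random element of $A_u$. Label each $v$ by choosing a random edge $e'=(u',v)$ and projecting a fresh random element of $A_{u'}$. Use arbitrary labels for empty lists. The expected fraction of satisfied edges is at least $\varepsilon^2$ times the probability of an intersection with both lists of size at most $1/\varepsilon$. That probability is thus at most $\eta/\varepsilon^2=\varepsilon$, which proves the claim.

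Put $\phi(u)=2^{-n_u}$ and $\chi(u)=\phi(u)\mathbf 1_{u\notin T}$. If the two projected sets are disjoint, the test has no adjacent center with probability at least $\phi(u)\phi(u')$ over $x$. In that event a client that is not itself open pays at least $2^z$. It pays $3^z$ if, in addition, $u,u'\notin T$.

Let $A=2^z-1$ and $B=3^z-2^z$. Rounding and opened clients contribute an error of $O(\varepsilon)N$, so the cost divided by $N$ is at least
$$1+A\,\mathbb E[\phi(u)\phi(u')]+B\,\mathbb E[\chi(u)\chi(u')]-O(\varepsilon)\ \ge\ 1+A(\mathbb E\phi)^2+B(\mathbb E\chi)^2-O(\varepsilon).$$
The inequality holds because $u$ and $u'$ are independent and identically distributed given $v$, and each is uniform on $U$.

For every integer $r\ge0$ we have $3\cdot2^{-r}\ge\frac52-r$ and $2\cdot2^{-r}\ge2-r$. Therefore
$$2\phi(u)+\chi(u)\ge\tfrac52-n_u-\tfrac12\mathbf 1_T(u),$$
and (2) gives $2\,\mathbb E\phi+\mathbb E\chi\ge3/2$. By Cauchy–Schwarz,
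$$A(\mathbb E\phi)^2+B(\mathbb E\chi)^2\ge\frac{9/4}{4/A+1/B}.$$
The right side is $9/20$ for $z=1$ and $135/92$ for $z=2$. So every solution costs at least $(\alpha_z-O(\varepsilon))N$.

This proves the lower bound in Theorem 3. Making the points $(u,a)$ clients as well changes each cost by $O(\varepsilon)N$, which proves Theorem 2. ∎

## A Omitted Proofs

This appendix proves Lemma 9. Write
$$H_y=(1-\nu+\nu qy)^{1/\nu},\qquad Y=((1-\nu)(1-q))^{1/\nu}.$$
The function $Z^{1/\nu}$ is the tail of a random variable that equals $\ell$, $2\ell+2m$ or $\infty$ with probabilities $1-H_y$, $H_y-Y$ and $Y$. Hence
$$E\le(H_y-Y)(\ell+2m)+Y(\beta-\ell)\qquad\text{and}\qquad E\le H_y(\beta-\ell).\tag{3}$$
Using $\beta\le3\ell+6\rho$ in the first bound gives $E\le\ell\,\Phi(y,t)$, where
$$\Phi(y,t)=H_y+Y+G(t)\Big(\frac{2(H_y-Y)}{G(y)}+\frac{6Y}{G(s)}\Big).$$
We have $t\le s$, since $\rho\le\ell$.

### A.1 Corner Inequalities

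The values of $\Phi$ at the corners of the square $[0,s]^2$ are:

- $\Phi_1=\Phi(s,s)=3H_s+5Y$;
- $\Phi_2=\Phi(0,s)=(1+2G(s))H_0+(7-2G(s))Y$;
- $\Phi_3=\Phi(s,0)=(1+2/G(s))H_s+(1+4/G(s))Y$;
- $\Phi_4=\Phi(0,0)=3H_0+(6/G(s)-1)Y$.

For $s\ge1/2$, define
$$\tau_0=\frac{3}{1+2G(1/2)/G(s)},\qquad\Delta=\frac{0.78\,(s-1/2)}{\tau_0}\cdot\frac{1-\nu}{\nu}.$$

**Claim 12.** *For all allowed $q$, $s$ and $\nu$, we have $\Phi_1,\Phi_2\le g(s)$ and $\Phi_3,\Phi_4\le g(0)$. If $s\ge1/2$, then also $\Phi_1,\Phi_2\le\gamma+\Delta$.*

*Proof.* We first reduce to four pairs $(q,s)$. For fixed $q$ and $\nu$, the function $H_s$ is increasing and convex in $s$. So $\Phi_1$, $\Phi_2$ and $G(s)(\Phi_3-g(0))$ are convex in $s$. Also, $\Phi_4$ is decreasing in $s$ and $\Delta$ is concave in $s$. At $s=1/2$, the last assertion coincides with the first. It therefore suffices to check the endpoints of the two demand intervals.

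Next we reduce each check to maximizing a concave function of $\nu$. Let
$$\varphi(\nu)=-\frac{\ln(1-\nu)}{\nu}=\sum_{r\ge0}\frac{\nu^r}{r+1}.$$
The coefficient of $\nu^r$ in $(\varphi')^2$ is at most $(r+1)\frac{r+1}{r+2}$, while in $\varphi''$ it is $(r+1)\frac{r+2}{r+3}$. Thus $(\varphi')^2\le\varphi''$, and $H_0=e^{-\varphi}$ is concave. So is $H_y(\nu)=H_0(a\nu)^a$, where $a=1-qy$.

With $\theta=-\ln(1-q)<1$, we have $Y=e^{-\varphi-\theta/\nu}$. For $\nu\ge\theta/2$,
$$(\varphi'-\theta/\nu^2)^2\le(\varphi')^2+\theta^2/\nu^4\le\varphi''+2\theta/\nu^3,$$
so $Y$ is concave there. For $\nu\le\theta/2$, we have $\nu Y'/Y\ge2-\nu/(1-\nu)\ge1$, so $Y/\nu$ is increasing there.

Let $\nu_1$ maximize $Y/\nu$, and replace $Y$ on $[0,\nu_1]$ by the chord from the origin. The result $\hat Y$ is concave and satisfies $\hat Y\ge Y$.

- For $q=0.45$, we have $\nu_1\approx0.419$ and the chord has slope about $0.1568$.
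- For $q=0.28$, we have $\nu_1\approx0.272$ and the chord has slope about $0.3420$.

With $\hat Y$ in place of $Y$, every function in the following table is concave in $\nu$. Its maximum can thus be certified by tangent lines on either side of the maximizer. The table gives the maxima rounded up, with approximate maximizers in parentheses.

| $(q,s)$ | $g(s)$ | $\Phi_1$ | $\Phi_2$ | $\Phi_3$ | $\Phi_4$ | $\Phi_1-\Delta$ | $\Phi_2-\Delta$ |
|---|---|---|---|---|---|---|---|
| $(.45,0)$ | 1.205 | 1.151 (.37) | 1.151 (.37) | 1.151 (.37) | 1.151 (.37) | – | – |
| $(.45,.75)$ | 1.790 | 1.721 (.49) | 1.711 (0) | 1.180 (.48) | 1.104 (0) | 1.574 (.59) | 1.253 (.45) |
| $(.28,.75)$ | 1.790 | 1.775 (.41) | 1.760 (.28) | 1.203 (.40) | 1.148 (.29) | 1.572 (.51) | 1.449 (.42) |
| $(.28,1)$ | 1.985 | 1.899 (.42) | 1.914 (0) | 1.192 (.41) | 1.111 (.16) | 1.585 (.58) | 1.345 (.47) |

The entries for $\Phi_1$ and $\Phi_2$ are below $g(s)$. Those for $\Phi_3$ and $\Phi_4$ are below $g(0)=1.205$. Those in the last two columns are below $\gamma=1.595$. ∎

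### A.2 Proof of Lemma 9

**Part 1.** The function $\Phi$ is affine and increasing in $t$. For any constant $c$, the expression $G(y)(\Phi(y,t)-c)$ equals $H_y\,(G(y)+2G(t))$ plus an affine function of $y$, so it is convex in $y$. An upper bound on $\Phi$ that holds at $y=0$ and $y=s$ therefore holds between them. Claim 12 now gives $\Phi(y,t)\le g(t_+)$.

**Part 2.** Scale so that $\ell_{\min}=1$, and let $\delta=t-1/2>0$. Since $qy\le0.3375$, we have $H_y\le e^{-0.6625}<0.516$.

*Case $\nu\le0.3$.* If $\ell\ge7/3$, the second bound in (3) gives $E\le0.516(9-\ell)_+\le\gamma\ell$. Otherwise, part 1 gives
$$E-\gamma\ell\le0.78\,\delta\ell\le0.78\,\delta\,(1-\nu)/\nu.$$

*Case $\nu>0.3$.* Hold $y$, $t$ and $s$ fixed, and scale $\ell$, $m$ and $\rho$ together. Substitute $\min\{3\ell+6\rho,9\}$ for $\beta$ in the first bound of (3). Up to
$$\ell=\tau:=\frac3{1+2G(t)/G(s)},$$
the resulting bound on $E-\gamma\ell$ is $\ell(\Phi-\gamma)$. Beyond $\tau$, its slope in $\ell$ is at most $H_y(1+2G(s)/G(y))-\gamma$.

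This slope is negative. By the convexity argument of part 1, it suffices to check two values of $y$. At $y=0$ we have $5.2H_0\le5.2\cdot0.7^{10/3}<1.584<\gamma$. At $y=s$ we have $3H_s<1.548<\gamma$.

Since $\tau\le\tau_0$, we conclude that $E-\gamma\ell\le\tau_0(\Phi-\gamma)_+$. It remains to show that
$$\tau_0\,(\Phi(y,t)-\gamma)\le0.78\,(t-\tfrac12)\,\frac{1-\nu}\nu\qquad\text{for }t\in[\tfrac12,s].$$
Both sides are affine in $t$. At $t=1/2$ the inequality follows from part 1. At $t=s$ it says $\Phi(y,s)\le\gamma+\Delta$, which follows from Claim 12 and convexity in $y$. ∎

## B Extension: The Tight Bound by Radii

We prove the algorithmic part of Theorem 3.

### B.1 The Algorithm and the Plan

Use a reference clustering that attains $\mathsf{RAD}$. Let $l_i$ be any core-set client of cluster $i$, and let $\rho_i=\langle R_i^z\rangle$. Every client has expected weight 1. By Markov's inequality, with probability $\Omega(\varepsilon)$ the core-set succeeds and $W\le(1+O(\varepsilon))\mathsf{RAD}$. We repeat the algorithm $O(\varepsilon^{-1}\log n)$ times.

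Say that $j$ *sees* $i$ if $L_i(j)=\rho_i$. Add to the LP the constraints $\xi_{ji}=\rho_i\mu_{ji}$, and $\mu_{ji}=0$ unless $j$ sees $i$. The reference clustering remains feasible, and now $\ell_i=\rho_i$. Algorithm 1 is otherwise unchanged.

Set
$$(p,q_T)=(\tfrac15,\tfrac35)\text{ for }z=1,\qquad(p,q_T)=(\tfrac7{23},\tfrac45)\text{ for }z=2,$$
and let $a=1-p$ and $\sigma=(1-2p)^2$.

Choose a maximal family of disjoint triples of indices such that each triple is seen by a common client. Each triple forms a block. With probability $q_T$ we open its client and drop a uniformly random member. Every client sees at most two of the remaining indices.

On the remaining indices, form a market with an edge $(u,\{i,i'\})$ whenever $u$ sees both $i$ and $i'$. All bids are $y(s)=s$. The demand is $\min\{1,p/s\}$ rounded up to a multiple of $1/M$, where $M=\lceil1/\varepsilon\rceil$, and it is 1 for $s\le0$.

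A component of tight edges is either bipartite or has all levels equal to $1/2$. In the latter case its demands are at most $2p+1/M\le2/3$. So Lemma 8 applies, and we take $h=M$.

Fix a client. At an additional cost of $O(\varepsilon)\ell_{\min}$, we may assume two things: the market indices that it sees are regular, and each is dropped with probability at most $p$ rather than $p+1/M$. An index in a triple is dropped with probability $q_T/3\le p$. Every index that the client sees is covered with probability at least $p$.

**Claim 13.** *For any $r\ge2$ indices seen by the client, the product of their probabilities of being uncovered is at most $\sigma(1-q_T)^{r-2}$.*

*Proof.* At most two of them are market indices. The levels of two such indices sum to at most 1, and for $p\le s\le1-p$,
$$\Big(1-\frac ps\Big)\Big(1-\frac p{1-s}\Big)=1-\frac{p(1-p)}{s(1-s)}\le\sigma.$$
An index of level at most $p$ is always covered. The cases with fewer market indices follow from $a(1-q_T)\le\sigma$ and $(1-q_T)^2\le\sigma$. ∎

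### B.2 Approximation Ratio

Condition on the partition and the representatives. Block $B$ now has a mass $\nu_B$, a length $\ell_B$, a cover probability $q_B$ and a drop probability $p_B$. By Lemma 7, it suffices to prove
$$\mathbb E[X_j]\le\alpha_z\sum_B\nu_B\ell_B.\tag{4}$$

Scale so that the least $\ell_B$ is 1; then $\beta\le3^z$. For $t\ge1$, let $w(t)$ be the mass of the blocks with $\ell_B>t$, and put
$$H(t)=\prod_{\ell_B\le t}(1-\nu_B+\nu_Bp_B),\qquad Y(t)=\prod_{\ell_B\le t}(1-\nu_B)(1-q_B).$$
Then $\sum_B\nu_B\ell_B=1+\int_1^\infty w$.

For $x\ge t$, the blocks with $t<\ell_B\le x$ all make offers above $x$ with probability at most
$$e^{-a(w(t)-w(x))}\le e^{-aw(t)}+w(x).$$
Let $T=(3/2)^z$. We bound $\Pr[X_j>x]$ in three ranges.

- For $1\le x\le T$, it is at most $H(x)$.
- For $T\le x\le2^z$, it is at most $H(t)e^{-aw(t)}+w(x)$ for every $t\in[1,T]$. We average this bound over $t$.
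- For $x=2^zt$ with $t\in[1,T]$, it is at most $Y(t)e^{-aw(t)}+w(x)$.

With $c=(2^z-T)/(T-1)$, integration gives
$$\mathbb E[X_j]\le1+\int_1^T\big[H+(cH+2^zY)e^{-aw}\big]dt+\int_T^\infty w(x)\,dx.$$
So (4) follows from the pointwise inequality
$$H+(cH+2^zY)e^{-aw}\le\frac{\alpha_z-1}{T-1}+\alpha_zw.\tag{5}$$
For $z=1$ we have $c=1$, and the constant on the right is $9/10$. For $z=2$ these are $7/5$ and $27/23$. Let $r\ge1$ be the number of blocks in the products.

**One block.** Here $H\le p+aw$ and $Y\le aw$. Using $e^x\ge1+x+x^2/2$, inequality (5) follows from
$$0.5-1.19w+0.744w^2\ge0\quad(z=1),\qquad0.44-1.38w+1.44w^2\ge0\quad(z=2).$$
Both quadratics have negative discriminant.

**At least two blocks, $w=0$.** Now (5) reads $(2^z-1)H+(3^z-2^z)Y\le\alpha_z-1$. By AM–GM and Claim 13,
$$H\le(1-a/r)^r,\qquad Y\le\sigma(1-q_T)^{r-2}(1-1/r)^r.$$
For $r=2$, these bounds give exactly $\alpha_z-1$.

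For $z=1$, they give less than $0.438$ when $r=3$, and less than $0.428+0.0212$ when $4\le r\le7$. When $r\ge8$, they give less than $e^{-0.8}+0.0006<0.45$.

For $z=2$, they give less than $1.41$ when $r=3$. When $r\ge4$, let $\kappa$ be the total mass of the at most two blocks represented by market indices. The other representatives are dropped with probability $4/15$, so
$$H\le(1-a\kappa/2)^2e^{-11(1-\kappa)/15}<0.482.$$
The middle expression is log-concave in $\kappa$ and is largest near $\kappa=0.148$. Hence $3H+5Y<1.446+0.012<135/92$.

**At least two blocks, $w>0$.** For $z=2$, first raise each $p_B$ to its upper bound, $p$ or $4/15$. Then add mass $w/r$ to each block. This returns us to the case $w=0$, and it lowers $H$ by at most $11w/15$ and $Y$ by at most $\sigma w$. Since $\frac{12}5\cdot\frac{11}{15}+4\sigma<2.38<\alpha_2$, inequality (5) follows.

For $z=1$, AM–GM gives $H\le\bar H$ and $Y\le\sigma(1-q_T)^{r-2}\zeta$, where
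$$\bar H=\Big(1-\frac{0.8(1-w)}r\Big)^r,\qquad\zeta=\Big(1-\frac{1-w}r\Big)^r.$$
With these bounds substituted, (5) holds at $w=0$ by the previous case. Because $r\ge2$, the derivatives in $w$ satisfy $\bar H'\le0.8\sqrt{\bar H}$ and $\zeta'\le\sqrt\zeta$. The derivative of the left side of (5) is therefore at most
$$0.8+0.8\big(\sqrt{\bar H}-\bar H\big)+0.72\big(\sqrt\zeta-0.8\zeta\big)\le0.8+0.2+0.225<\alpha_1.$$

This proves (5), and hence (4). The algorithm thus finds a solution of cost at most $(\alpha_z+O(\varepsilon))\mathsf{RAD}$. Rescaling $\varepsilon$ completes the proof of Theorem 3. ∎
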